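\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\ep{\varepsilon}

\begin{document}

\title[Complexity of first-price auctions]{BERNOULLI SUMS AND THE COMPLEXITY OF\\
FIRST-PRICE AUCTIONS WITH INDEPENDENT VALUES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 91B26, 68Q17, 60E}
\keywords{First-price auction, Bayes--Nash equilibrium, PPAD, Poisson approximation}

\begin{abstract}
We determine the complexity of approximate Bayes--Nash equilibria in the
first-price auction with independent private values, a common prior and
uniform tie-breaking. If the bids are the multiples of $1/M$, then for every
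$\gamma>0$ the accuracy $M^{-1-\gamma}$ is PPAD-complete, while the accuracy
$(1+\gamma)/M$ can be reached in polynomial time. For real bids we obtain a
fully polynomial approximation scheme. Both results rest on relative bounds
for the generating function of the number of tied bidders.
\end{abstract}

\maketitle

\section{{\bf Introduction}}

Let $n\ge2$ bidders have independent values $v_1,\dots,v_n\in[0,1]$, whose
distributions $F_1,\dots,F_n$ are known to everyone. Each bidder sees her own
value and chooses, possibly at random, one of the bids
$0=b_0<\dots<b_M\le1$. A highest bidder, selected uniformly, receives the item
and pays her bid. Write $G_{jk}$ for the probability that bidder $j$ bids at
most $b_k$, with $G_{j,-1}=0$.

Given that no rival of $i$ bids above $b_k$, the number $W$ of rivals who bid
$b_k$ is a sum of independent Bernoulli variables. Hence $i$ wins with the bid
$b_k$ with probability
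\begin{equation}\label{H}
H_{ik}=\E\,\frac1{1+W}\,\prod_{j\ne i}G_{jk}
=\int_0^1\prod_{j\ne i}\big((1-t)\,G_{j,k-1}+t\,G_{jk}\big)\,dt.
\end{equation}
The regret of this bid at the value $v$ is
$\max_l\,(v-b_l)H_{il}-(v-b_k)H_{ik}$. A profile of strategies is an
{\it $\ep$-equilibrium} if the expected regret of every bidder is at most
$\ep$. It is {\it well-supported} if the regret is at most $\ep$ almost surely.
We prove hardness for the weaker notion and give an algorithm for the stronger
one. The bids are listed in the input. Each $F_i$ is given explicitly by
rational data, and has either a finite support or a piecewise constant density.

The model goes back to Vickrey \cite{V}. Equilibria exist, cf. Athey \cite{A},
and the question is how hard it is to find one. Filos-Ratsikas,
Giannakopoulos, Hollender, Lazos and Po\c cas \cite{F1} showed that for
priors with densities as above the problem lies in PPAD. The same holds for
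finite supports \cite{F2}. These papers also prove PPAD-hardness, but only for
{\it subjective} priors, where different bidders hold different beliefs about
the same rival. The case of a common prior was posed as an open problem in
\cite{F1}.

Chen and Peng \cite{C-P} obtained hardness for a common prior when the
tie-breaking rule is part of the input and may treat three-way ties
non-uniformly. For the uniform rule they gave a polynomial algorithm for each
fixed $\ep$. For correlated priors, the existence of pure equilibria is
NP-hard to decide \cite{F3}. To our knowledge, the standard model
\eqref{H} has remained open, with neither a hardness result nor an algorithm
polynomial in $1/\ep$. Our main result settles it.

\begin{theorem}\label{hard}
Fix $\gamma>0$. It is PPAD-complete to find an $M^{-1-\gamma}$-equilibrium of a
first-price auction with independent values, a common prior, uniform
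tie-breaking and bids $0,\frac1M,\frac2M,\dots,1$. This holds both for finitely
supported priors and for piecewise constant densities.
\end{theorem}

The exponent cannot be improved unless PPAD is solvable in polynomial time.
Put $b_{M+1}=1$, and let $\Delta=\max_k\,(b_{k+1}-b_k)$.

\begin{theorem}\label{easy}
For any set of bids, a well-supported $(\Delta+\ep)$-equilibrium can be
computed in time polynomial in $1/\ep$ and the size of the input. The bound on
the regret holds even against deviations to arbitrary real bids. No bidder
bids above her value, and the strategies are pure if the priors have
densities.
\end{theorem}

Applying Theorem \ref{easy} to a fine grid, we see that discrete and
continuous bidding behave in opposite ways.

\begin{corollary}
If all bids in $[0,1]$ are allowed, an $\ep$-equilibrium can be computed in
time polynomial in $1/\ep$ and the size of the input. For finite sets of bids
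there is no such algorithm, unless PPAD is solvable in polynomial time.
\end{corollary}

Our expansion of $H_{ik}$ resembles bounds in the work of Bobkov, Chistyakov and G\"otze
\cite{B-C-G} on the Poisson approximation. They study a Bernoulli sum through
Cauchy's formula for its generating function, and obtain {\it relative} errors
in terms of the sum $\lambda$ of the parameters and the sum $\lambda_2$ of
their squares. For the variable $W$, with logarithmic parameters, a Taylor
expansion leads to
\begin{equation}\label{intro}
\log H_{ik}=\frac12\sum_{j\ne i}\log\,(G_{j,k-1}G_{jk})
+\frac{\lambda^2}{24}+\frac{\lambda_2}{12}+O(\lambda^4).
\end{equation}
The first term defines a constant-sum game, and this gives Theorem \ref{easy}.
For Theorem \ref{hard} we choose the priors so that this game has a large
family of equilibria. The quadratic terms of \eqref{intro} select among them,
and we make them carry an arbitrary polymatrix game.

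Several ingredients have earlier sources. Logarithms of bid
distributions appear in the classical differential equations for asymmetric
auctions, cf. \cite{Le}. The linear program of Section 3 is the one for
zero-sum polymatrix games \cite{C-C-D-P}. Concentrating the prior near zero, so
that a short expansion of the payoffs suffices, follows \cite{C-P}. Hiding a
polymatrix game in a perturbation of a fixed game is a standard device, used in
\cite{C-D-O} for anonymous games (see \cite{Li} for recent progress on these).
There the reduction may choose which functional of the counts each player
receives. Here the functional is fixed by \eqref{H}.

Section 2 contains the bounds behind \eqref{intro}, and Section 3 the
algorithm. The reduction occupies Sections 4--7. The plan is as follows:

\vskip2mm
1. \ Introduction

2. \ General bounds on winning probabilities

3. \ Proof of Theorem 1.2

4. \ A skew-symmetric linear system

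5. \ Construction of the priors

6. \ Localization of equilibria

7. \ Proof of Theorem 1.1

\section{{\bf General Bounds on Winning Probabilities}}

Formula \eqref{H} remains valid when bidders may abstain, if $G_{j,-1}$ is
the probability that $j$ abstains. Whenever all $G_{j,k-1}$ are positive, put
$$
d_{jk}=\log\frac{G_{jk}}{G_{j,k-1}},\qquad
\widehat H_{ik}=\prod_{j\ne i}\sqrt{G_{j,k-1}\,G_{jk}}.
$$
Then $\log H_{ik}=\log\widehat H_{ik}+\Psi\big((d_{jk})_{j\ne i}\big)$, where
$$
\Psi(d)=\log\int_0^1\prod_j\big((1-t)\,e^{-d_j/2}+t\,e^{d_j/2}\big)\,dt.
$$

\begin{proposition}\label{psi}
Let $d_j\ge0$, $\lambda=\sum d_j$ and $\lambda_2=\sum d_j^2$. Then
$0\le\Psi(d)\le\lambda/2$. If $\lambda\le1/4$, then
$$
\Big|\Psi(d)-\frac{\lambda^2}{24}-\frac{\lambda_2}{12}\Big|\le3\lambda^4,
\qquad
\Big|\partial_j\Psi(d)-\frac{\lambda+2d_j}{12}\Big|\le48\lambda^3.
$$
\end{proposition}

\begin{proof}
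By convexity of the exponential, the integrand lies between
$e^{(t-1/2)\lambda}$ and $e^{\lambda/2}$. The first claim follows by Jensen's
inequality.

For complex $d$ with $\|d\|_1\le1$, the integrand differs from $1$ by at most
$e^{1/2}-1<2/3$. So $\Psi$ is analytic there and $|\Psi|\le2$. The substitution
$t\to1-t$ shows that $\Psi$ is even. The $j$-th factor is
$1+(t-\frac12)d_j+\frac18d_j^2+\cdots$, so the quadratic part of $\Psi$ is
$$
\frac18\sum_jd_j^2+\frac1{12}\sum_{j<l}d_jd_l
=\frac{\lambda^2}{24}+\frac{\lambda_2}{12}.
$$
Apply Cauchy's formula to $w\mapsto\Psi(wd)$ on the circle $|w|=1/\|d\|_1$. The
homogeneous part of degree $r$ is then at most $2\|d\|_1^r$ in modulus. Hence
the remainder is at most $3\|d\|_1^4$ for $\|d\|_1\le1/2$. A second
application, in the variable $d_j$ on a circle of radius $\lambda$, bounds the
derivative of the remainder by $3(2\lambda)^4/\lambda$.
\end{proof}

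In particular,
\begin{equation}\label{sandwich}
\widehat H_{ik}\le H_{ik}\le\prod_{j\ne i}G_{jk}\le\widehat H_{i,k+1},
\end{equation}
the last inequality for $k<M$. Since $G_{jM}=1$, the main term is linear in the
array $d=(d_{jk})$:
$$
\log\widehat H_{ik}=L_{ik}(d),\qquad
L_{ik}(d)=-\sum_{j\ne i}\Big(\frac12\,d_{jk}+\sum_{l>k}d_{jl}\Big).
$$

\begin{proposition}\label{zero}
For every real array $d$,
$$
\sum_{i,k}d_{ik}\,L_{ik}(d)=-\sum_{i<j}\Big(\sum_kd_{ik}\Big)\Big(\sum_ld_{jl}\Big).
$$
\end{proposition}

\begin{proof}
For $i<j$, the coefficient of $-d_{ik}d_{jl}$ on the left is
$1_{\{l>k\}}+1_{\{k>l\}}+2\cdot\frac12\,1_{\{k=l\}}=1$.
\end{proof}

We regard the value of a bidder as a non-decreasing function of her
{\it quantile} $q$, which is uniform on $(0,1]$, and we write $\nu$ for the
measure $dq/q$. If the bid of $i$ is a non-decreasing function $\beta_i(q)$,
then
\begin{equation}\label{mass}
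d_{ik}=\nu\{q:\beta_i(q)=b_k\}.
\end{equation}
Monotonicity of the bids will follow from the identity
\begin{equation}\label{cross}
\log\frac{v'-b}{v'-b'}+\log\frac{v-b'}{v-b}
=\log\Big(1+\frac{(v'-v)(b-b')}{(v-b)(v'-b')}\Big)>0,
\end{equation}
valid for $b'<b<v<v'$. If a bidder bids $b$ at the value $v$ and $b'$ at the
value $v'$, the left side is the total gain in logarithmic utility from
exchanging the two bids. The winning probabilities cancel in this sum.

\section{{\bf Proof of Theorem 1.2}}

Put $\sigma=1/\lceil10n/\ep\rceil$. For the moment, let the quantiles
$q\le\sigma$ abstain, and round all values down to multiples of $\sigma$. This
divides $(\sigma,1]$, for each bidder $i$, into at most $1+1/\sigma$ intervals
$J_{it}$, with distinct rounded values $v_{it}$ and masses
$\omega_{it}=\nu(J_{it})>0$.

We allow the pair $(i,t)$ the bids $b_k<v_{it}$, and put
$a_{itk}=\log(v_{it}-b_k)$. If $v_{it}=0$, we allow only $b_0$ and put
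$a_{it0}=0$. Consider variables $x_{itk}\ge0$ and $u_{it}$, for allowed $k$,
subject to
$$
\sum_kx_{itk}=\omega_{it},\qquad
u_{it}\ge a_{itk}+L_{ik}(d),\qquad\text{where }\ d_{ik}=\sum_tx_{itk}.
$$
We minimize the non-negative quantity
\begin{equation}\label{lp}
\sum_{i,t,k}x_{itk}\,\big(u_{it}-a_{itk}-L_{ik}(d)\big).
\end{equation}
By Proposition \ref{zero} it equals
$\sum\omega_{it}u_{it}-\sum x_{itk}a_{itk}$ plus a constant. So this is a
linear program of polynomial size.

Its value is zero. Indeed, regard the pairs $(i,t)$ as players with mixed
strategies $x_{itk}/\omega_{it}$ and payoffs $a_{itk}+L_{ik}(d)$. This is a
finite game. At any Nash equilibrium, with $u_{it}$ the equilibrium payoffs,
the sum \eqref{lp} vanishes.

Thus an optimal solution uses only bids which maximize $a_{itk}+L_{ik}(d)$. By
\eqref{cross}, higher values use weakly higher bids. Split each $J_{it}$ into
consecutive intervals of $\nu$-measure $x_{itk}$, in the order of $k$, and let
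them bid $b_k$. The strategies are non-decreasing, so \eqref{mass} applies.
Hence every bid $b_k$ used at a rounded value $v$ maximizes
$(v-b_k)\widehat H_{ik}$, and this maximum is non-negative.

Consider a deviation to a real bid $b<v$, and let $b_l\le b<b_{l+1}$. If
$b_{l+1}\ge v$, its utility is at most $\Delta$. Otherwise, by
\eqref{sandwich}, its utility is at most
$$
(v-b_l)\prod_{j\ne i}G_{jl}\le\Delta+(v-b_{l+1})\widehat H_{i,l+1}
\le\Delta+(v-b_k)\widehat H_{ik}\le\Delta+(v-b_k)H_{ik}.
$$

Now let each abstaining quantile make a bid $b_k\le v$ which is best against
this profile for its rounded value $v$. By the same inequalities, this bid is
within $\Delta$ of any real deviation. The change moves every winning
probability by at most $n\sigma$. Restoring the true values adds at most
$\sigma$ to any regret. So all regrets are at most
$\Delta+(2n+1)\sigma\le\Delta+\ep/2$. If $F_i$ has a density, then
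$q=F_i(v_i)$, and the strategy is pure.

Finally, we replace $a_{itk}$ and $\omega_{it}$ by rational approximations,
split $J_{it}$ in the proportions given by the resulting program, and round the
division points. Polynomially many digits suffice to keep the masses positive,
to preserve the strict inequalities \eqref{cross}, and to change the regrets by
less than $\ep/2$. \qed

\section{{\bf A Skew-Symmetric Linear System}}

We start from the following theorem of Chen, Paparas and Yannakakis
\cite{C-P-Y}, in the form stated in \cite{C-D-O}. In a polymatrix game with $m$
players, two actions each, and pairwise payoffs in $[0,1]$, it is PPAD-hard to
find a mixed profile in which no player uses an action that is worse than her
other action by more than $1/m$.

Write the mixed strategy of player $a$ as $(1\pm x_a)/2$. Multiply the payoff
differences by $4m^2$ and round their coefficients to integers. It follows that
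the next problem is PPAD-hard. Given an integer matrix $A$ with
$|A_{ab}|\le4m^2$ and an integer vector $c$ with $|c_a|\le4m^3$, find
$x\in[-1,1]^m$ such that, for every $a$,
\begin{equation}\label{poly}
(Ax+c)_a>1\ \Rightarrow\ x_a=1,\qquad (Ax+c)_a<-1\ \Rightarrow\ x_a=-1.
\end{equation}

From now on $m\ge2$, and $O^*(y)$ denotes a quantity bounded in absolute value
by $y$ times a fixed polynomial in $m$. These polynomials will not depend on
the parameters $\eta$ and $M$ introduced in Section 5.

Let $V\subset\{1,\dots,n\}\times\{1,\dots,K-1\}$. We extend each $z\in\R^V$ by
zero outside $V$, and write $z_k=(z_{ik})_i\in\R^n$. The operator
$$
(\Gamma z)_{ik}=\sum_{j\ne i}\,(z_{j,k+1}-z_{j,k-1}),\qquad(i,k)\in V,
$$
is skew-symmetric on $\R^V$. It will represent the first term of
\eqref{intro}. The quadratic terms will be represented by
$$
\varphi_1(u)=0,\qquad\varphi_i(u)=2u_1+\sum_{j\ne i}u_j\quad(i\ge2),\qquad u\in\R^n,
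$$
through the bilinear forms
\begin{equation}\label{Q}
Q(u',u)=\sum_iu_i'\,\varphi_i(u)
=\Big(\sum_{i\ge2}u_i'\Big)\Big(3u_1+\sum_{i\ge2}u_i\Big)-\sum_{i\ge2}u_i'u_i
\end{equation}
and
$$
\Phi(z',z)=\frac1{12}\sum_{k=1}^KQ(z_k'-z_{k-1}',\,z_k-z_{k-1}).
$$
We show that, by the choice of $V$ alone, the restriction of $\Phi$ to the
kernel of $\Gamma$ can be made close to a multiple of $A$.

\begin{proposition}\label{machine}
Given $A$, one can construct in polynomial time integers $n,K$, a number
$\Lambda\ge1$, a set $V$ with $m$ distinguished positions called inputs, and a
linear map $P:\R^m\to\R^V$ such that $Px$ equals $x$ on the inputs. The numbers
$n,K,\Lambda$ and the entries of $P$ are $O^*(1)$. With $V'$ the set of the
other positions, the following hold.

{\rm a)} $\Gamma P=0$.

{\rm b)} If $z\in\R^V$ equals $x$ on the inputs, then
$\|z-Px\|_\infty=O^*\big(\max_{V'}|\Gamma z|\big)$.

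{\rm c)} For all $x\in[-1,1]^m$ and every coordinate vector $e_a$,
$$
|\Phi(Pe_a,Px)-\Lambda\,(Ax)_a|\le\Lambda/4.
$$
\end{proposition}

\begin{proof}
We view $z_1,z_3,\dots,z_{K-1}$ as the successive states of $n$ registers. A
register $i$ is {\it occupied} at an odd time $k$ if $(i,k)\in V$. Otherwise it
is {\it free} and holds $0$. At time $1$ the occupied registers are
$2,\dots,m+1$. These positions are the inputs, and they hold $x_1,\dots,x_m$.

\vskip2mm
{\bf Steps.} A step from time $k$ to time $k+2$ is specified by a set $I$ of
registers and two distinct registers $p,r\notin I$. We put into $V$ the
positions $(I\cup\{p\})\times\{k+1\}$ and $(I\cup\{r\})\times\{k+2\}$. Write
$u=z_k$ and $\tilde u=z_{k+2}$, and let $S$ and $\tilde S$ be the sums of their
coordinates. The equations $(\Gamma z)_{i,k+1}=\xi_i$ for $i\in I\cup\{p\}$ read
$\tilde S-\tilde u_i=S-u_i+\xi_i$. Since $\tilde u_p=0$, they have the unique
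solution
\begin{equation}\label{step}
\tilde S=S-u_p+\xi_p,\qquad
\tilde u_i=u_i-u_p+\xi_p-\xi_i\ \ (i\in I),\qquad
\tilde u_r=\tilde S-\sum_{i\in I}\tilde u_i.
\end{equation}
Define $Px$ at odd times by running all steps with $\xi=0$, and let it vanish
at even times. Then a) holds, whatever the steps are.

\vskip2mm
{\bf Operations.} We use three combinations of steps, described for $\xi=0$.

{\it Addition.} Let $C$ be a set of occupied registers, and $I$ the set of the
other occupied ones. Take $p$ free, and $r$ either free or in $C$. The step
replaces the contents of $C$ by their sum, placed in $r$, and keeps everything
else. In particular, we can move a content to a free register. With $C=\{r\}$
we repeat the state.

{\it Copying.} Let register $j$ hold $y$, let $J$ be the set of the other
occupied registers, and let $j',r$ be free. First make the step
$(I,p,r)=(J\cup\{j'\},j,r)$. It lowers $S$ and the contents of $J$ by $y$, and
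puts $-y$ into $j'$. Next make the step $(J\cup C,j',r)$, where $C$ consists of
$j$ and $t$ further free registers. This restores $S$ and the contents of $J$,
and puts $y$ into every register of $C$. Hence $r$ holds $-ty$. So we have kept
the old state, and gained $t$ copies of $y$ and one copy of $-ty$.

{\it Rewriting.} Suppose that the contents are integer linear forms in $x$,
with sum $S(x)$, and that $m$ {\it data} registers hold $x_1,\dots,x_m$. Let
$y_1,\dots,y_s$ be any list of integer linear forms beginning with
$x_1,\dots,x_m$, and put $\ell=S-\sum y_j$. Produce each of the forms
$$
\ell,\quad y_1+\ell,\quad\dots,\quad y_s+\ell
$$
by copying the data registers and making one addition. Then make a closing
step, in which $p$ holds $\ell$, the set $I$ holds the forms $y_j+\ell$, and
$r$ is free. By \eqref{step}, the new state consists of $y_1,\dots,y_s$ and a
zero. The registers holding $y_1,\dots,y_m$ become the data registers.

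\vskip2mm
{\bf The program.} Let $N$ and $T$ be integers to be chosen. For
$b=1,\dots,m$ in turn, rewrite the state so that it consists of
$$
x_1,\dots,x_m,\qquad 3N\text{ further copies of }x_b,\qquad N\big((Ax)_b-x_b\big).
$$
Move the last form to register $1$, which is used for nothing else. Then repeat
this state $T$ times. The number of registers, all coefficients, and the number
of steps other than repetitions are polynomial in $m$ and $N$. They do not
depend on $T$.

\vskip2mm
{\bf Proof of c).} Since $Px$ vanishes at even times, $\Phi(Pe_a,Px)$ is one
sixth of the sum of $Q((Pe_a)_k,(Px)_k)$ over odd $k$. By \eqref{Q}, the $b$-th
repeated state contributes to this sum the term
$$
\big(3N\,1_{\{a=b\}}+1\big)\Big(3N(Ax)_b+\sum_jx_j\Big)-3N\,1_{\{a=b\}}\,x_b-x_a.
$$
Summing over $b$ gives $9N^2(Ax)_a+O(Nm^4)$. Take for $N$ a large constant
multiple of $m^4$, so that the error is at most $N^2$. Then take $T$ polynomial
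in $m$ and so large that all the other states together contribute at most
$TN^2$ in absolute value. We get c) with $\Lambda=\frac32\,TN^2$.

\vskip2mm
{\bf Proof of b).} Run the program with $x=0$ and arbitrary $|\xi_i|\le1$ in
every step. We claim that all contents are $O^*(1)$.

By \eqref{step}, an addition or a copying acts on the actual contents as
described above, up to an additive error $O(n)$ in each register. Let $\bar x$
be the actual contents of the data registers at the start of a rewriting. Each
form produced in it comes from the data registers through one round of copying
and one addition, and is merely kept by the other operations. So its register
holds the value of this form at $\bar x$, up to $O^*(1)$. After the closing
step, the registers of $I$ therefore hold $y_j(\bar x)+O^*(1)$. In particular,
the new data registers hold $\bar x+O^*(1)$.

Thus the errors in the data add up without being amplified, and all the forms
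produced stay $O^*(1)$. The content of the register $r$ of a closing step is
never copied or used as $u_p$, and it is dropped at the next closing step.
Hence $u_p=O^*(1)$ in every step. The first two formulas in \eqref{step} now
bound $S$ and the remaining carried contents, and the third bounds
$\tilde u_r$. This proves the claim.

Let $B$ be the block of $\Gamma$ whose rows are the even positions of $V'$ and
whose columns are the odd positions of $V'$. By \eqref{step} it is invertible,
and by the claim the entries of $B^{-1}$ are $O^*(1)$. The restriction of
$\Gamma$ to $V'\times V'$ is
$\big(\begin{smallmatrix}0&-B^{\mathsf T}\\ B&0\end{smallmatrix}\big)$, so its
inverse also has entries $O^*(1)$. Since $z-Px$ is supported on $V'$ and
$\Gamma(z-Px)=\Gamma z$, we obtain b).
\end{proof}

\section{{\bf Construction of the Priors}}

Take $n,K,V,P,\Lambda$ from Proposition \ref{machine}. The registers become the
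bidders. Fix $h=O^*(1)$ with $\|Px\|_\infty\le h/2$ on $[-1,1]^m$. Put
$h_{ik}=1$ on the inputs, $h_{ik}=h$ on $V'$, and $h_{ik}=0$ outside $V$. We
regard $c$ as an element of $\R^V$ supported on the inputs.

Let $\eta=m^{-C}$, where the constant $C$ is so large that each of the
finitely many bounds $O^*(\eta)$ below is as small as we need. Until the end of
Section 7 we change the unit of money, so that the bids are $0,1,\dots,M$. Here
$M$ is any integer with $M\ge4\eta^{-4}$.

We first prescribe a reference distribution of bids. For $1\le k\le K$ let
$$
d^0_{1k}=\eta^3\,\big(1+(K-k)\eta\big),\qquad
d^0_{ik}=\eta^4\,\big(1+(K-k)\eta\big)\quad(i\ge2),
$$
and let $d^0_{ik}=0$ for $k>K$. Put $G^0_{ik}=\exp\{-\sum_{l>k}d^0_{il}\}$ for
$k\ge0$, so that $\prod_iG^0_{i0}=1-O^*(\eta^3)$. Let $H^0_{ik}$ be the
corresponding winning probabilities, and for $k\ge1$ put
$$
\lambda_{ik}=\sum_{j\ne i}d^0_{jk},\qquad\rho_{ik}=\log\frac{H^0_{i,k+1}}{H^0_{ik}}.
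$$
For $k\le K$ we have $\eta^4\le\lambda_{ik}\le2\eta^3$ and
$\lambda_{ik}-\lambda_{i,k+1}\ge\eta^5$. By Proposition \ref{psi},
$\rho_{ik}=\frac12(\lambda_{ik}+\lambda_{i,k+1})+O(\eta^6)$. Hence
\begin{equation}\label{chain}
\lambda_{i1}>\rho_{i1}>\lambda_{i2}>\rho_{i2}>\dots>\lambda_{iK}>\rho_{iK}>0,
\end{equation}
with all gaps at least $0.4\,\eta^5$. Also $\rho_{ik}=0$ for $k>K$.

The prior of bidder $i$ has finitely many atoms, which we call {\it types}.
Each type occupies an interval of quantiles and has one or two {\it assigned}
bids. Write $G^\pm_{ik}=G^0_{ik}\exp\{\pm\eta^6h_{ik}\}$ and
$$
v(k,s)=k+1+\frac1{e^s-1},\qquad\text{so that}\qquad
\log\frac{v(k,s)-k}{v(k,s)-k-1}=s.
$$
The types are the following.

\vskip2mm
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llll}
type & quantiles & value & assigned bids\\ \hline
zero & $(0,G^0_{i0}]$ & $0$ & $0$\\
fixed, $1\le k\le K$ & $(G^+_{i,k-1},G^-_{ik}]$ & $v(k,\lambda_{ik})$ & $k$\\
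swing, $(i,k)\in V$ & $(G^-_{ik},G^+_{ik}]$ &
$v(k,\rho_{ik}+\eta^9\Lambda c_{ik})$ & $k,\ k+1$
\end{tabular}
\end{center}
\vskip2mm

These intervals partition $(0,1]$, since $d^0_{ik}\ge\eta^4>2\eta^6h$ for
$k\le K$. Along the positive types, in the order of their quantiles, $k$ does
not decrease. The parameter $s$ stays in $[\eta^4,2\eta^3]$ and drops each time
by at least $\eta^5/3$. As $-\partial_sv\ge\eta^{-6}/8$ in this range,
consecutive values increase by at least $1$. All positive values lie in
$[\eta^{-3}/3,\,2\eta^{-4}]$.

The strategy $\beta_i^0(q)=\min\{k:q\le G^0_{ik}\}$ uses only assigned bids and
has the reference distribution. For a type of bidder $i$ with value $v>0$, let
$$
U^0(l)=\log(v-l)+\log H^0_{il},\qquad1\le l<v.
$$

\begin{lemma}\label{margin}
If $b$ is assigned to a positive type and $b'\in[1,v)$ is not, then
$U^0(b)-U^0(b')\ge\eta^5/4$. For a swing type,
$U^0(k)-U^0(k+1)=\eta^9\Lambda c_{ik}$.
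\end{lemma}

\begin{proof}
Let $v=v(k,s)$. We have
$$
U^0(l+1)-U^0(l)=\rho_{il}-\log\frac{v-l}{v-l-1}.
$$
The logarithm increases with $l$ and equals $s$ at $l=k$. This gives the second
claim. By \eqref{chain}, the increment is at least $\eta^5/3$ for $l<k$. It is
at most $-\eta^5/3$ for $l>k$, and also for $l=k$ if the type is fixed. The
first claim follows.
\end{proof}

\section{{\bf Localization of Equilibria}}

The bidders are not obliged to make their assigned bids, and we must exclude
equilibria far from $\beta^0$. This is done with the constant-sum identity.

\begin{proposition}\label{local}
Any $\eta^{30}$-equilibrium of the auction of Section 5 can be changed, with
probability $O^*(\eta^{15})$ for each bidder, into a profile with the following
properties.

{\rm a)} Every bid used by a positive type maximizes its logarithmic utility
$U(l)=\log(v-l)+\log H_{il}$ up to $\eta^{10}$.

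{\rm b)} Every type uses only its assigned bids.
\end{proposition}

\begin{proof}
All values are zero with probability at least $0.9$. If somebody bids above
zero in that event, the winner loses at least $1$, whereas the bid $0$ costs
nothing. The expected regrets sum to at most $n\eta^{30}$, so each zero type
bids above zero with probability at most $2n\eta^{30}$. Consequently
$H_{i1}\ge0.8$, while $H_{i0}\le1/n$. Thus, for a positive type, the best
utility exceeds $3$, and the bid $0$ and all bids $l\ge v$ have regret at least
$1$.

Let the zero types bid $0$. For the positive types, replace each bid of regret
above $\eta^{15}$ by a best response. By Markov's inequality, each bidder
changes her bid with probability $O^*(\eta^{15})$. The utilities of bids $l<v$
change by $O^*(\eta^{11})$, since $v\le2\eta^{-4}$. This proves a), and the
positive types now use only bids in $[1,v)$.

For two different positive types of one bidder, the quantity \eqref{cross} is
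at least $\log(1+\eta^8/4)>2\eta^{10}$. So higher types use weakly higher bids.
After sorting the bids within each type, we may write the strategies as
non-decreasing functions $\beta_i(q)$. Since $G_{i0}=G^0_{i0}$,
\begin{equation}\label{total}
\sum_{k\ge1}d_{ik}=\sum_{k\ge1}d^0_{ik}=O^*(\eta^3).
\end{equation}
Put $D_i(l)=L_{il}(d-d^0)$ for $l\ge1$. By \eqref{total} and Proposition
\ref{psi},
\begin{equation}\label{D}
D_i(l)=U(l)-U^0(l)+O^*(\eta^6).
\end{equation}
By \eqref{mass}, \eqref{total} and Proposition \ref{zero} applied to $d-d^0$,
\begin{equation}\label{energy}
\sum_i\int_{G^0_{i0}}^1\big[D_i(\beta_i(q))-D_i(\beta^0_i(q))\big]\,d\nu(q)=0.
\end{equation}

By \eqref{D}, the integrand equals
$$
\big[U(\beta_i)-U(\beta_i^0)\big]+\big[U^0(\beta_i^0)-U^0(\beta_i)\big]+O^*(\eta^6).
$$
If $\beta_i(q)$ is not assigned, this is at least $\eta^5/5$, by a) and Lemma
\ref{margin}. If $\beta_i(q)$ is assigned, the integrand is zero for a fixed
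type and at least $-O^*(\eta^6)$ for a swing type. The swing types have total
$\nu$-measure $O^*(\eta^6)$. Therefore \eqref{energy} shows that the quantiles
with unassigned bids have measure $O^*(\eta^7)$.

It follows that $\nu\{\beta_i\ne\beta_i^0\}=O^*(\eta^6)$ for every $i$. By
\eqref{mass}, we get $D_i(l)=O^*(\eta^6)$ for all $i$ and $l$. So the integrand
in \eqref{energy} never reaches $\eta^5/5$, and no unassigned bid is used.
\end{proof}

\section{{\bf Proof of Theorem 1.1}}

Membership in PPAD is proved in \cite{F1} for densities and in \cite{F2} for
finite supports, even when the regret is bounded separately at each value. It
remains to prove hardness.

\vskip2mm
{\bf Linearization.}
Take a profile as in Proposition \ref{local}. By b),
\begin{equation}\label{z}
G_{ik}=G^0_{ik}\exp\{\eta^6z_{ik}\},\qquad z\in\R^V,\quad|z_{ik}|\le h_{ik}.
\end{equation}
Here $z_{ik}=h_{ik}$ if the swing type $(i,k)$ always bids $k$, and
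$z_{ik}=-h_{ik}$ if it always bids $k+1$. Let $x\in[-1,1]^m$ be the restriction
of $z$ to the inputs.

Fix $1\le k\le K$. We have $d_{jk}-d^0_{jk}=\eta^6(z_{jk}-z_{j,k-1})$. On the
segment joining $(d^0_{jk})_j$ to $(d_{jk})_j$, the first coordinate is
$\eta^3+O^*(\eta^4)$ and the others are $O^*(\eta^4)$. We apply Proposition
\ref{psi} to the rivals of $i$. Up to $O^*(\eta^4)$, the derivative
$\partial_j\Psi$ equals
$$
0\ \ \text{if }i=1,\qquad
\frac{\eta^3}{4}\ \ \text{if }i\ge2,\ j=1,\qquad
\frac{\eta^3}{12}\ \ \text{if }i,j\ge2.
$$
Hence
\begin{equation}\label{expand}
\log\frac{H_{ik}}{H^0_{ik}}=\frac{\eta^6}2\sum_{j\ne i}\,(z_{j,k-1}+z_{jk})
+\frac{\eta^9}{12}\,\varphi_i(z_k-z_{k-1})+O^*(\eta^{10}).
\end{equation}

For the swing type $(i,k)$, put $f_{ik}=\eta^{-6}\,(U(k)-U(k+1))$ if
$|U(k)-U(k+1)|>\eta^{10}$, and $f_{ik}=0$ otherwise. By Proposition
\ref{local}\,a),
\begin{equation}\label{vi}
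f_{ik}>0\ \Rightarrow\ z_{ik}=h_{ik},\qquad f_{ik}<0\ \Rightarrow\ z_{ik}=-h_{ik}.
\end{equation}
Lemma \ref{margin} and \eqref{expand} give
$$
f_{ik}=-\frac12\,(\Gamma z)_{ik}+\eta^3\Lambda c_{ik}
-\frac{\eta^3}{12}\,\big[\varphi_i(z_{k+1}-z_k)-\varphi_i(z_k-z_{k-1})\big]+O^*(\eta^4).
$$
Summing by parts, we obtain for every $z'\in\R^V$ with entries $O^*(1)$
\begin{equation}\label{weak}
\langle z',f\rangle=-\frac12\,\langle z',\Gamma z\rangle
+\eta^3\big(\Phi(z',z)+\Lambda\,\langle z',c\rangle\big)+O^*(\eta^4).
\end{equation}

\vskip2mm
{\bf The positions of $V'$.}
Take $z'=z-Px$, which vanishes on the inputs. Since $\Gamma P=0$ and $\Gamma$
is skew-symmetric, $\langle z',\Gamma z\rangle=\langle z',\Gamma z'\rangle=0$.
Using \eqref{vi} and $\|Px\|_\infty\le h/2$, we get
$$
\frac h2\sum_{V'}|f_{ik}|\le\langle z-Px,f\rangle=O^*(\eta^3).
$$
As $f=-\frac12\Gamma z+O^*(\eta^3)$, it follows that $\Gamma z=O^*(\eta^3)$ on
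$V'$. By Proposition \ref{machine}\,b),
\begin{equation}\label{close}
\|z-Px\|_\infty=O^*(\eta^3).
\end{equation}
In particular $|z_{ik}|<h$ on $V'$. By \eqref{vi}, the vector $f$ vanishes on
$V'$.

\vskip2mm
{\bf The inputs.}
Now take $z'=Pe_a$ in \eqref{weak}. The left side is the value $f_a$ of $f$ at
the $a$-th input. Moreover,
$\langle Pe_a,\Gamma z\rangle=-\langle\Gamma Pe_a,z\rangle=0$. By \eqref{close}
and Proposition \ref{machine}\,c),
$$
\Big|\frac{f_a}{\eta^3\Lambda}-(Ax+c)_a\Big|\le\frac14+O^*(\eta)<\frac12.
$$
Together with \eqref{vi}, this shows that $x$ satisfies \eqref{poly} with the
thresholds $\pm\frac12$ in place of $\pm1$.

The bid distributions of the original $\eta^{30}$-equilibrium differ from those
in \eqref{z} by $O^*(\eta^{15})$. From them we can therefore compute $x$ up to
$O^*(\eta^9)$. Replace each computed coordinate that is within $\eta$ of $\pm1$
by $\pm1$. This recovers exactly the coordinates of $x$ which equal $\pm1$, and
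changes $Ax$ by $O^*(\eta)$. The result solves \eqref{poly}.

\vskip2mm
{\bf Rational data, densities and scaling.}
Choose an integer $M\ge4\eta^{-4}$, polynomial in $m$, with
$M^{-\gamma}\le\eta^{30}/2$. Let $\zeta$ be a small constant multiple of
$\eta^{30}/M$. Round the values and probabilities of the types to rational
numbers. If densities are wanted, also spread each atom uniformly over a short
interval to its right. With $O(\log m)$ digits we can arrange that the new
value of each bidder is coupled to the old one, differing from it by at most
$\zeta$ outside an event of probability $\zeta$.

Any profile for the new priors induces one for the old priors: a bidder draws
her new value from the coupling and bids accordingly. The bid distributions
stay the same, and the expected regrets change by $O(M\zeta)$. So an
$\frac12\eta^{30}$-equilibrium for the new priors has the bid distributions of
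an $\eta^{30}$-equilibrium for the old ones. These are all that we used to
solve \eqref{poly}.

Finally, divide all values and bids by $M$. The values now lie in $[0,1]$, the
bids are $0,\frac1M,\dots,1$, and all regrets are divided by $M$. Since
$M^{-1-\gamma}\le\eta^{30}/(2M)$, any $M^{-1-\gamma}$-equilibrium of this
auction yields a solution of \eqref{poly} in polynomial time. \qed

\end{document}
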